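\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\fe{\mathfrak{e}}
\def\eps{\varepsilon}
\def\les{\lesssim}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Global rigidity for symplectic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $P$ with the following property. If the symplectic billiard in a strictly convex $C^1$ domain has an invariant curve of periodic orbits for each rotation number $p/q$ with $p\le P$, then the domain is an ellipse. These curves accumulate only at the boundary. We assume no closeness to an ellipse, no symmetry and no foliation.
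\end{abstract}

\section{Introduction and the main result}

Symplectic billiards, due to Albers and Tabachnikov \cite{AT}, are the dynamical systems whose periodic orbits are the inscribed polygons of critical area. The analogue of Birkhoff's conjecture states that only ellipses are integrable. The known results are of two kinds.

The global results require a continuum of invariant curves. Baracco and Bernardi \cite{BB} assume that the whole phase cylinder is foliated. Baracco, Bernardi and Nardi \cite{BBN} assume central symmetry and a foliation up to rotation number $\frac14$. The local result of Tsodikovich \cite{T} requires only curves of periodic orbits with rotation numbers $\frac1q$, but the domain must be $C^1$ close to an ellipse, in terms of a given $C^{127}$ bound.

The picture for Birkhoff billiards is similar. The results based on rotation numbers $\frac1q$ and related families \cite{ADK,KS,Ko,Hu} are perturbative, while the recent global theorem of \cite{OA} uses a foliated neighborhood of the boundary. Innami's theorem \cite{In} is global and uses a sequence of convex caustics, but their rotation numbers tend to $\frac12$.

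Here we prove a global result from a discrete family of invariant curves, like the one in \cite{T}. By a \emph{domain} we always mean a bounded strictly convex planar domain with $C^1$ boundary.

\begin{theorem}\label{thm:main}
There is an integer $P$ with the following property. Let $\Omega$ be any domain. Suppose that for each $\frac pq\in(0,\frac12)$ with $p\le P$, the symplectic billiard in $\Omega$ has an invariant curve of periodic orbits with rotation number $\frac pq$. Then $\Omega$ is an ellipse.
\end{theorem}

\begin{remark}
In particular, the single sequence of rotation numbers $N/q$, $q>2N$, with $N=P!$, characterizes ellipses among all domains. The integrability assumption of \cite{T} is the case $P=1$. We do not reach this value, and since the proof uses compactness, it gives no numerical value of $P$. We also do not settle the version of the conjecture in which integrability is assumed only near the boundary.
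\end{remark}

Theorem \ref{thm:main} follows from two statements. The first says that finitely many invariant curves bring an arbitrary domain close to an ellipse.

\begin{theorem}\label{thm:iso}
Let $P\ge2$. Suppose that $\Omega$ has invariant curves of periodic orbits for all $\frac pq\in(0,\frac12)$ with $q\le P$. Then some affine image of $\Omega$ satisfies
\[
\Big(\frac{4\pi\,\mathrm{area}}{\mathrm{perimeter}^2}\Big)^2\ge1-\frac{8\pi^2}{P}.
\]
\end{theorem}

The second, which takes most of the work, is local rigidity without any bound on higher derivatives.

\begin{theorem}\label{thm:local}
For every $\rho_0\in(0,\frac12]$ there are $P$ and $\eps>0$ with the following property. Let $\Omega$ be within Hausdorff distance $\eps$ of the unit disc. Suppose that it has invariant curves of periodic orbits for all $\frac1q$ with $q\ge3$, and for all $\frac pq\in(0,\rho_0)$ with $p\le P$. Then $\Omega$ is an ellipse.
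\end{theorem}

The method of \cite{ADK,T} linearizes the condition at rotation number $\frac1q$. Roughly speaking, this is legitimate when the $q$-th harmonic of the boundary is much smaller than $q^{-4}$, whereas convexity allows it to be of order $q^{-2}$. We cover the range in between by comparing orbits with their translates. This is a finite difference form of Hopf's argument \cite{Ho}, which was brought to billiards by Bialy \cite{B1}, applied to Newton's equation in \cite{BP}, and made effective in \cite{B2}. The new point is that the argument needs no foliation: neighboring curves of periodic orbits control the region between them (Lemma \ref{lem:gap}). We also use standard ideas from Aubry--Mather theory \cite{MF} and a form of velocity averaging \cite{GLPS}.

\textbf{Structure of the paper:} Section \ref{sec:bg} contains the definitions and the variational facts that we need. Section \ref{sec:proof} begins with a plan and then proves the three theorems.

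\section{Background}\label{sec:bg}

In this section we describe the phase space, attach a nonnegative function to each invariant curve, and study the region between two neighboring curves.

\subsection{Symplectic billiards}

Let $\gamma$ be a regular, counterclockwise, $2\pi$-periodic parametrization of $\partial\Omega$, and let $[\cdot,\cdot]$ be the determinant. Let $x^*>x$ be the next parameter at which the tangent is parallel to $\gamma'(x)$. The phase cylinder $\cP$ is the strip $\{x\le y\le x^*\}$ modulo $(2\pi,2\pi)$. We often work on the strip itself, and we always write
\[
t=y-x,\qquad u=\tfrac12(x+y).
\]
As a generating function we take twice the area cut off by a chord:
\[
A(x,y)=\int_x^y[\gamma,\gamma']-H(x,y),\qquad H(x,y)=[\gamma(x),\gamma(y)].
\]
Points $x,y,z$ are consecutive on an orbit if $A_2(x,y)+A_1(y,z)=0$, that is, if $\gamma(z)-\gamma(x)$ is parallel to $\gamma'(y)$. The function $J=-A_{12}=[\gamma'(x),\gamma'(y)]$ is positive inside $\cP$, so $(x,y)$ determines $z$. We put $dm=J\,dx\,dy$.

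\subsection{Invariant curves}

An \emph{invariant curve} is the graph in $\cP$ of an increasing homeomorphism $f$ of $\R$ which commutes with translation by $2\pi$ and satisfies
\begin{equation}\label{eq:S}
A_2(f^{-1}x,x)=-A_1(x,fx)=:S_f'(x).
\end{equation}
For smooth positively curved boundaries, Birkhoff's theorem says that all essential invariant curves have this form. The two boundary components of $\cP$ are invariant curves, with rotation numbers $\frac01$ and $\frac12$. We also write the graph as $t=\tau_f(u)$. Along it, $0\le dx,dy\le2\,du$.

The \emph{defect} of $f$ is
\[
d_f(x,y)=\int_{fx}^{y}\int_x^{f^{-1}y'}J(x',y')\,dx'\,dy'.
\]
It is the $m$-measure of the curved triangle bounded by the graph and by the horizontal and vertical segments through $(x,y)$. Thus $d_f\ge0$ on $\cP$, and $d_f=0$ on the graph. Differentiating in $x$ and in $y$ shows that there is a constant $\alpha_f$ with
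\begin{equation}\label{eq:defect}
d_f(x,y)=A(x,y)+\alpha_f-S_f(y)+S_f(x).
\end{equation}
In particular, $\alpha_f=d_f(x,x)$ for every $x$. Summing \eqref{eq:defect} shows that periodic orbits of $f$ minimize $\sum A$ among closed chains in $\cP$ with the same period and winding number. Since $A\ge0$ and $S_f'(x)=\int_x^{fx}J\,dy$, summing along an orbit also gives
\begin{equation}\label{eq:alphasmall}
\alpha_f\le\rho\,m(\cP),
\end{equation}
where $\rho$ is the rotation number of $f$.

\subsection{Rational integrability}

\begin{definition}
An invariant curve $f$ \emph{consists of periodic orbits} with rotation number $\frac pq$ if $f^q(x)=x+2\pi p$ for all $x$. Let $f,g$ be two such curves, with rotation numbers $\frac pq<\frac{p'}{q'}$ satisfying $p'q-pq'=1$. The annulus $\Gamma=\{fx\le y\le gx\}$ is called a \emph{gap}.
\end{definition}

Here $f<g$, since curves which meet share an orbit. We write $|\Gamma|=m(\Gamma)$, $\bar q=\max\{q,q'\}$ and $\Psi=S_g-S_f$. Let $f_\Gamma$ be the boundary curve with the smaller denominator, and let $d_\Gamma$ be the defect of the \emph{other} boundary curve.

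\begin{lemma}\label{lem:gap}
Every gap has the following properties.
\begin{enumerate}
\item[(a)] Both coordinate projections of $m|_\Gamma$ equal $d\Psi$. Moreover,
\[
\tfrac pq|\Gamma|\le\alpha_g-\alpha_f\le\tfrac{p'}{q'}|\Gamma|,\qquad \Psi(gx)-\Psi(x)\ge\alpha_g-\alpha_f.
\]
\item[(b)] The sum of $d_\Gamma$ over a period of any orbit of $f_\Gamma$ is at most $|\Gamma|/\bar q$. In particular, $d_\Gamma\le|\Gamma|/\bar q$ on $\Gamma$.
\item[(c)] There is a periodic $f_\Gamma$-invariant measure $\mu_\Gamma$ on $\R$, of mass $|\Gamma|$ per period, such that for all compactly supported $\Phi\in C^1(\R)$,
\[
\Big|\int\Phi\,d\mu_\Gamma-\int\Phi\,d\Psi\Big|\le\frac{|\Gamma|}{\bar q}\int|\Phi'|\,dx.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The two expressions in \eqref{eq:S} give $\Psi'(x)=\int_{fx}^{gx}J(x,y)\,dy$ and $\Psi'(y)=\int_{g^{-1}y}^{f^{-1}y}J(x,y)\,dx$. Put $\Delta=\alpha_g-\alpha_f$. By \eqref{eq:defect},
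\begin{equation}\label{eq:gap}
d_g(x,fx)=\Delta-\Psi(fx)+\Psi(x),\qquad d_f(x,gx)=\Psi(gx)-\Psi(x)-\Delta.
\end{equation}
Hence the sum of $d_g$ over a period of $f$ is $\Sigma=q\Delta-p|\Gamma|$, and the sum of $d_f$ over a period of $g$ is $\Sigma'=p'|\Gamma|-q'\Delta$. Both are nonnegative, and $q'\Sigma+q\Sigma'=|\Gamma|$. A defect increases as one moves vertically away from its curve, so (a) and (b) follow.

For (c), suppose that $f_\Gamma=f$; the other case is the same. Put $\tilde\Psi=\frac1q\sum_{j=0}^{q-1}\Psi\circ f^j$. Then $\tilde\Psi\circ f-\tilde\Psi=\frac pq|\Gamma|$, so $\mu_\Gamma=d\tilde\Psi$ is invariant. By \eqref{eq:gap} and (b), the oscillation of $\tilde\Psi-\Psi$ is at most $|\Gamma|/\bar q$. Integration by parts finishes the proof.
\end{proof}

Part (c) is an inequality of Denjoy--Koksma type.

Recall that consecutive fractions with denominators at most $P$ satisfy $p'q-pq'=1$ and $q+q'>P$. Passing to reciprocals, consecutive fractions with \emph{numerators} at most $P$ satisfy $p'q-pq'=1$ and $p+p'>P$. For the corresponding gaps,
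\begin{equation}\label{eq:farey}
\frac1{\bar q}\le\frac2P\cdot\frac{p'}{q'}.
\end{equation}

\subsection{Notation}

We write $X\les Y$ for $X\le CY$, and $X\asymp Y$ for $X\les Y\les X$. The constants do not depend on $P$ or on auxiliary parameters, unless this is indicated by a subscript. The symbol $o(\cdot)$ refers to $P\to\infty$ with all auxiliary parameters fixed.

Let $D=-i\,d/dx$. Fix a smooth even function $0\le\psi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. We use two standard facts.
\begin{itemize}
\item[(F1)] If $g_j$ has spectrum in $\zeta_0+[(j-1)\lambda,(j+1)\lambda]$, then the mean of $|\sum g_j|^2$ over any interval of length at least $1/\lambda$ is $\les\sum\norm{g_j}_\infty^2$.
\item[(F2)] If $g$ has spectrum in an interval of length $\les1/\omega$, then
\[
\sup_{|x'-x|\le20\omega}|g(x')|^2\les\frac1\omega\int\frac{|g(x')|^2\,dx'}{(1+|x'-x|/\omega)^{10}}.
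\]
\end{itemize}
For (F1), multiply by a band-limited majorant of the interval and use Plancherel's theorem. For (F2), write $g$ as its convolution with a Schwartz kernel.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The plan is as follows.
\begin{enumerate}
\item We prove Theorem \ref{thm:iso} (Subsection \ref{sub:iso}).
\item For a sequence of counterexamples to Theorem \ref{thm:local}, we select a frequency $\xi_*$ at which the deviation from the circle is largest in a suitable sense (Subsection \ref{sub:freq}). This controls the invariant curves and the action (Subsections \ref{sub:curves} and \ref{sub:dec}).
\item According to the size of the deviation at $\xi_*$, there are three cases. We exclude them in Subsections \ref{sub:A}--\ref{sub:C}.
\item We collect the results in Subsection \ref{sub:end}.
\end{enumerate}

\subsection{The isoperimetric estimate}\label{sub:iso}

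\begin{proof}[Proof of Theorem \ref{thm:iso}]
The given curves divide $\cP$ into gaps with $\bar q\ge P/2$. Let $\varphi_\sigma$ be the homeomorphism of the boundary which advances the normal angle $\theta$ by $\sigma$. It commutes with $x\mapsto x^*$, so it acts on $\cP$. Put $H^\sigma(x,y)=H(\varphi_\sigma x,\varphi_\sigma y)$. By \eqref{eq:defect},
\[
H^\sigma-H=d_\Gamma(x,y)-d_\Gamma(\varphi_\sigma x,\varphi_\sigma y)+\Phi(y)-\Phi(x)
\]
with a periodic function $\Phi$. Parts (a) and (b) of Lemma \ref{lem:gap} give
\begin{equation}\label{eq:globalHopf}
\int_\cP(H^\sigma-H)\,dm\le\sum_\Gamma\frac{|\Gamma|^2}{\bar q}\le\frac2P\,m(\cP)^2\le\frac{|\partial\Omega|^4}{2P},
\end{equation}
where $|\partial\Omega|$ is the perimeter.

Now write the boundary as a complex function of the normal angle, $\gamma(\theta)=\sum\gamma_je^{ij\theta}$. The product $H^\sigma J$ is symmetric, so its integral over $\cP$ is half of its integral over the torus. Expanding the two determinants,
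\[
\int_\cP H^\sigma dm=\det\oint\gamma(\theta+\sigma)\otimes d\gamma(\theta)
=\frac14\Big|\oint\overline{\gamma(\theta+\sigma)}\,d\gamma(\theta)\Big|^2-\frac14\Big|\oint\gamma(\theta+\sigma)\,d\gamma(\theta)\Big|^2.
\]
For $\sigma=0$ this is $\mathrm{area}(\Omega)^2$. The last two integrals are $2\pi i\sum j|\gamma_j|^2e^{-ij\sigma}$ and $2\pi i\sum j\gamma_j\gamma_{-j}e^{-ij\sigma}$. By Parseval's identity, the mean of $\int_\cP H^\sigma dm$ over $\sigma$ is
\begin{equation}\label{eq:parseval}
\pi^2\sum_{j\ge1}j^2\big(|\gamma_j|^2-|\gamma_{-j}|^2\big)^2.
\end{equation}
Replace $\Omega$ by an $SL_2(\R)$ image of least perimeter. The first variation gives $\oint e^{2i\theta}|d\gamma|=0$. Since $d\gamma=ie^{i\theta}|d\gamma|$, we have $\gamma_{-1}=0$ and $\gamma_1=|\partial\Omega|/2\pi$. So \eqref{eq:parseval} is at least $|\partial\Omega|^4/16\pi^2$, and \eqref{eq:globalHopf} gives the result.
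\end{proof}

\subsection{Choice of the frequency}\label{sub:freq}

Until Subsection \ref{sub:end}, suppose that Theorem \ref{thm:local} fails. Then there is a sequence of non-elliptic domains which converge to the unit disc and satisfy its integrability assumption with $P\to\infty$. We suppress the index, and pass to subsequences freely. ``Curves'' and ``gaps'' now refer to the rotation numbers with numerators at most $P$.

After affine maps tending to the identity, the domains have area $\pi$, centroid $0$ and scalar inertia tensor. Write $\gamma(x)=r(x)e^{ix}$ with $r=1+n$. Then $\int(r^2-1)=\int r^3e^{ix}=\int r^4e^{2ix}=0$, so
\begin{equation}\label{eq:low}
|\hat n(j)|\les\norm n_\infty^2\qquad(|j|\le2).
\end{equation}
The function $n$ is not constant. Convexity gives $\norm n_{C^1}\to0$, and also $n''\le r+2r'^2/r\le2$ in the sense of distributions.

For $0<\kappa\le\frac1{10}$, define
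\[
U(\xi)=\kappa\xi^{-3/4},\qquad \lambda(\xi)=\max\{1,\xi^2U(\xi)\},\qquad a(\xi)=\frac{U(\xi)\lambda(\xi)}{\xi^2},\qquad \xi_0=(10\kappa)^{-4}.
\]
Note that $\xi_0U(\xi_0)=\frac1{10}$. Informally, a wave packet of frequency $\xi$, length $1/\lambda(\xi)$ and amplitude $a(\xi)$ changes the step of a resonant orbit by about $U(\xi)$. The quantity
\[
\max_{1\le\xi\le\xi_0}\ \frac1{a(\xi)}\Big\lVert\psi\Big(\frac{D-\xi}{\lambda(\xi)}\Big)n\Big\rVert_\infty
\]
is continuous in $\kappa$. It tends to infinity as $\kappa\to0$, because $n$ is not constant. It is $\les\kappa^{-8}\norm n_\infty$, because $a(\xi)\ge U(\xi_0)^2$. So we can choose $\kappa=o(1)$ for which it equals $1$. After a rotation, there is $\xi_*\in[1,\xi_0]$ with
\begin{equation}\label{eq:extremal}
\Big|\psi\Big(\frac{D-\xi_*}{\lambda(\xi_*)}\Big)n(0)\Big|=a(\xi_*).
\end{equation}
Along a subsequence, one of the following holds:
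\begin{itemize}
\item[(A)] $\xi_*^2U(\xi_*)\to0$;
\item[(B)] $\xi_*^2U(\xi_*)\gtrsim1$ and $\xi_*U(\xi_*)\to0$;
\item[(C)] $\xi_*U(\xi_*)\gtrsim1$, that is, $\xi_*\asymp\xi_0$.
\end{itemize}
In each case we will contradict \eqref{eq:extremal}.

Put $n^\flat=\psi(D/\xi_0)n$. Let $\xi\ge1$, and let $\Theta$ be a multiplier whose kernel has $L^1$ norm $\les1$. If $\Theta$ is supported in a subinterval of $\pm[\xi/8,8\xi]$ of length $\les\lambda(\xi)$, then
\begin{equation}\label{eq:piece}
\norm{\Theta(D)n^\flat}_\infty\les a(\xi).
\end{equation}
Indeed, split $\Theta$ into boundedly many parts with supports much shorter than $\lambda(\xi)$. Each part either annihilates $n^\flat$, or factors through one of the multipliers in the definition of $\kappa$ or its reflection.

\begin{lemma}\label{lem:reg}
We have $\norm n_{C^1}\les\kappa$, $\norm{n-n^\flat}_\infty\les\xi_0^{-2}$ and $\norm{(n-n^\flat)'}_\infty\les\xi_0^{-1}$. Moreover,
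\[
|n'(x)-n'(y)|\les\kappa|x-y|^{3/4}+\xi_0^{-1}.
\]
\end{lemma}

\begin{proof}
The dyadic block of $n^\flat$ at frequency $\xi$ is a sum of $\les\xi/\lambda(\xi)$ pieces as in \eqref{eq:piece}, so it is $\les\kappa\xi^{-7/4}$. Summing, we see that $n^\flat-\hat n(0)$ has $C^{1,3/4}$ norm $\les\kappa$, and that $\norm{(n^\flat)''}_\infty\les1$.

Convolve the positive measure $2-n''$ with a nonnegative kernel of width $1/\xi_0$ and spectrum in $[-\xi_0/2,\xi_0/2]$. The result involves only $n^\flat$, so it is bounded. Hence the variation of $n'$ on any interval of length $1/\xi_0$ is $\les1/\xi_0$. This gives the bounds on $n-n^\flat$. Finally, $\hat n(0)$ is controlled by \eqref{eq:low}.
\end{proof}

\subsection{Invariant curves near the circle}\label{sub:curves}

Write $A(x,y)=A_0(t)+L(x,y)$, where $A_0(t)=t-\sin t$ corresponds to the circle. With $r=r(x)$ and $r_+=r(y)$,
\[
A=\int_x^yr^2-rr_+\sin t,\qquad J=(rr_++r'r_+')\sin t+(r'r_+-rr_+')\cos t.
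\]
In particular, $L_2=r(r_+-r-tr_+')+O(\kappa t^2)$, and similarly for $L_1$. Let $b(x,y)=\operatorname{osc}_{[x,y]}n'+\kappa t$. For bounded $t\ge0$ we get
\begin{equation}\label{eq:L}
|L|\les t^2b,\qquad |L_1|+|L_2|\les tb,\qquad |J-\sin t|\les b,\qquad b\les\kappa t^{3/4}+\xi_0^{-1}.
\end{equation}
The part of $L(x,x+t)$ which is linear in $n$ is $\Lambda_t(D)n$, where
\[
\Lambda_t(\zeta)=2\,\frac{e^{i\zeta t}-1}{i\zeta}-(1+e^{i\zeta t})\sin t.
\]
The quadratic part is the error of the trapezoid rule for $n^2$, plus $\frac t2(n(y)-n(x))^2+n(x)n(y)A_0(t)$. Therefore
\begin{equation}\label{eq:lin}
L(x,x+t)=\Lambda_t(D)n(x)+O(\kappa t^2b).
\end{equation}

For the circle, the curve $t=\omega$ has the constant $\alpha(\omega)=\sin\omega-\omega\cos\omega$. We say that a curve $f$ has \emph{label} $\omega\in[0,\pi]$ if $\alpha_f=\alpha(\omega)$. Its \emph{rotation angle} is $2\pi$ times its rotation number. With $h=S_f-A_0'(\omega)x$, equation \eqref{eq:defect} becomes
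\begin{equation}\label{eq:h}
d_f(x,y)=B_\omega(t)+L(x,y)-h(y)+h(x),\qquad B_\omega(t)=\int_\omega^t(t-t')\sin t'\,dt'.
\end{equation}
For small $\omega$ and $0\le t\les\omega$ we have $B_\omega(t)\asymp\omega(t-\omega)^2$.

\begin{lemma}\label{lem:steps}
Suppose that $\omega$ and $\eps=\kappa\omega^{-1/4}$ are small enough. If the label or the rotation angle of $f$ equals $\omega$, then the label, the rotation angle and all values of $\tau_f$ are $\omega(1+O(\eps^{1/4}))$.
\end{lemma}

\begin{proof}
Suppose first that the label is at most $\omega$. Let $y=fx$ and $t\ge\omega$. The triangle defining $d_f(u,u)$ contains $[x,u]\times[u,y]$, so by \eqref{eq:L},
\[
\omega^3\gtrsim\alpha_f\ge A(x,y)-A(x,u)-A(u,y)\ge A_0(t)-2A_0(t/2)-C\eps t^3\gtrsim t^3.
\]
Here we used $t\le\pi+o(1)$. Thus all steps of $f$ are $\les\omega$.

Now let the label equal $\omega$. Take an orbit segment from $x$ to $y$, with steps $t_j$ and total length $\asymp\eps^{-1/2}\omega$. We can also join $x$ to $y$ by equal steps of size $\omega(1+O(\sqrt\eps))$. Summing \eqref{eq:h} along the equal steps, where $d_f\ge0$, gives $h(y)-h(x)\les\sqrt\eps\,\omega^3$. Summing it along the orbit, where $d_f=0$, then gives $\sum B_\omega(t_j)\les\sqrt\eps\,\omega^3$. This proves the claim for a given label.

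Finally, let the rotation angle be $\omega$. The label is small by \eqref{eq:alphasmall}. It is $\gtrsim\omega$ by the first paragraph, applied with a small multiple of $\omega$. So the previous case applies.
\end{proof}

For such a curve, and for $\omega/4\le t\le4\omega$, we have $J\asymp\omega$ and
\begin{equation}\label{eq:d}
d_f(x,y)\gtrsim\omega\,(t-\tau_f(u))^2,\qquad \int_Id_f(x,x+t)\,dx\les\omega\int_{I^+}(t-\tau_f)^2\,du.
\end{equation}
Here $I$ is any interval and $I^+$ is its $10\omega$-neighborhood. The first bound holds because, $f$ being monotone, the triangle contains a square of side $\frac12|t-\tau_f(u)|$. For the second, note that a point $(u',t')$ can lie in the triangle of $(x,x+t)$ only if $t'$ is between $t$ and $\tau_f(u')$, and then only for an $x$-interval of length $|t-t'|$.

\subsection{The resonant part of the action}\label{sub:dec}

Let $\xi\ge3$ satisfy $\xi U(\xi)\to0$. Put
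\[
\omega=2\pi/\xi,\qquad U=U(\xi),\qquad \ell=1/\lambda(\xi),\qquad b(x)=b(x-10\omega,x+10\omega).
\]
Fix a smooth even $\psi_1$, supported in $(-\frac34,\frac34)$, with $\sum_{p\in\Z}\psi_1(\cdot-p)=1$. From now on $p$ indexes harmonics. Let
\[
F_p=\psi_1(D/\xi-p)\,\Lambda_\omega(D)n^\flat .
\]
For $p\ne0$ and a parameter $K\ge1$, put $\lambda_p=\lambda(|p|\xi)$ and
\[
G_p=\psi\Big(\frac{D-p\xi}{K\lambda_p}\Big)F_p,\qquad G=\sum_{p\ne0}G_p .
\]
By \eqref{eq:piece},
\begin{equation}\label{eq:G}
\norm{G_p}_\infty\les K\omega\,a(|p|\xi).
\end{equation}
The next lemma says that $G$ is the main part of $L$, up to terms which telescope along orbits.

\begin{lemma}\label{lem:dec}
There are functions $Z,z$ and a number $\epsilon\les1$, with $\epsilon\to0$ if $\xi\to\infty$, such that
\begin{equation}\label{eq:dec}
|L(x,y)-Z(y)+Z(x)-G(x)|\les\omega|t-\omega|\,z(x)+\epsilon\,\omega U^2\qquad(\omega/2\le t\le2\omega).
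\end{equation}
For any $\frac\omega2$-separated points $x_j$ in an interval of length $\ell$,
\begin{equation}\label{eq:z}
\omega\sum z(x_j)^2\les(K^{-1}+\epsilon)\,\ell U^2,\qquad \omega\sum b(x_j)^2\les\epsilon\,\ell U^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\xi_0^{-1}=o(U)$ and $\kappa\omega\asymp\omega^{1/4}U$. So \eqref{eq:lin} and Lemma \ref{lem:reg} give $L(x,x+\omega)=\sum_pF_p+O(\epsilon\omega U^2)$.

For $p\ne0$ put $Z_p=(e^{i\omega D}-1)^{-1}(F_p-G_p)$. This vanishes if $\lambda_p\ge2\xi$. Otherwise, cut its spectrum into intervals of length $\asymp\lambda_p$, at distances $\asymp|j|\lambda_p$ from $p\xi$, where $|j|\gtrsim K$. On such an interval $|e^{i\omega\zeta}-1|\asymp\omega|j|\lambda_p$. By \eqref{eq:piece}, the corresponding piece of $Z_p'$ is
\[
\les\frac{|p|\xi}{\omega|j|\lambda_p}\,\omega\,a(|p|\xi)\asymp\frac{\omega U}{|p|^{7/4}|j|}.
\]
By (F1), the root mean square of $Z_p'$ on intervals of length $\ell$ is $\les\omega U|p|^{-7/4}K^{-1/2}$. By (F2), the same holds for its local suprema. These bounds are summable in $p$.

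For $p=0$, let $Z_0$ be a primitive of the function obtained from $n^\flat$ by the multiplier
\[
\frac{i\zeta\,\Lambda_\omega(\zeta)}{e^{i\omega\zeta}-1}\,\psi_1(\zeta/\xi)
=\Big(2-\zeta\sin\omega\cot\frac{\omega\zeta}2\Big)\psi_1(\zeta/\xi)
=\omega^2\zeta^2g_1(\omega\zeta)+\omega^2g_2(\omega\zeta).
\]
Here $g_1,g_2$ are uniformly smooth and compactly supported. Then $Z_0(x+\omega)-Z_0(x)=F_0(x)$.

Both $b$ and $Z_0'/\omega$ are bounded by $C(\kappa\omega+\xi_0^{-1})$ plus the contributions of the dyadic blocks of $(n^\flat)'$. The block at frequency $\zeta$ contributes
\[
\les\min\{1,\zeta/\xi\}\,U(\zeta)=U\min\{(\zeta/\xi)^{1/4},(\zeta/\xi)^{-3/4}\}.
\]
The sum is $\les U$, and its tails in $\zeta/\xi$ are uniformly small. For $\zeta\asymp\xi$, (F1) and \eqref{eq:piece} bound the mean square of the block on intervals of length $\ell$ by $CU^2\lambda(\xi)/\xi$. This is $o(U^2)$ if $\xi\to\infty$. With (F2), we obtain the second bound in \eqref{eq:z}, and the same bound for the local suprema of $Z_0'/\omega$.

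Put $Z=\sum Z_p$ and $z(x)=b(x)+\omega^{-1}\sup_{[x,x+2\omega]}|Z'|$. Then \eqref{eq:dec} holds for $t=\omega$. For other $t$, integrate $L_2-Z'$ from $x+\omega$ to $y$ and use \eqref{eq:L}.
\end{proof}

\subsection{Case (A): linearization}\label{sub:A}

This case follows the idea of \cite{ADK,T}, and uses only the rotation numbers $\frac1q$. Here $\lambda(\xi_*)=1$, so \eqref{eq:extremal} gives an integer $q\ge1$ with $|q-\xi_*|<1$ and $|\hat n(q)|\gtrsim U(q)/q^2$. Since $q^2U(q)\to0$, the next lemma is a contradiction.

\begin{lemma}
If $q^2U(q)\to0$, then $|\hat n(q)|\les U(q)^2$.
\end{lemma}

\begin{proof}
For $q\le2$ this follows from \eqref{eq:low} and Lemma \ref{lem:reg}. For $q\ge3$, use Lemma \ref{lem:dec} with $\xi=q$ and $K=1$. Let $\tilde G$ be the sum of those $G_p$ for which $\lambda_p=1$. It is $\omega$-periodic, and its $q$-th Fourier coefficient is $-2\hat n(q)\sin\omega$. By \eqref{eq:G},
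\[
|G-\tilde G|\les\omega U^2\sum|p|^{-3/2}\les\omega U^2,\qquad |\tilde G'|\les\omega^2U\sum|p|^{-7/4}\les\omega^2U.
\]
Consider a $q$-gon $x_0,\dots,x_q=x_0+2\pi$ with steps $t_j=\omega(1+o(1))$, and put $X=\sum(t_j-\omega)^2$. Then $|x_j-x_0-j\omega|\le\sqrt{qX}$. Since $Z'$ is periodic, Lemma \ref{lem:dec} gives
\[
\sum A(x_j,x_{j+1})=\mathrm{const}+\sum B_\omega(t_j)+q\,\tilde G(x_0)+O\big(\omega U\sqrt{qX}+q\omega U^2\big).
\]
As $\sum B_\omega(t_j)\gtrsim\omega X$, the action is at least $\mathrm{const}+q\tilde G(x_0)-Cq\omega U^2$. The equally spaced $q$-gon through a point $x_0'$ has action at most $\mathrm{const}+q\tilde G(x_0')+Cq\omega U^2$.

By assumption, a minimizing $q$-gon passes through every $x_0$. Its steps are $\omega(1+o(1))$. For $q\to\infty$ this is Lemma \ref{lem:steps}, and for bounded $q$ it follows from minimality and the strict convexity of $A_0$ on $[0,\pi]$. Hence $\tilde G(x_0)-\tilde G(x_0')\les\omega U^2$ for all $x_0,x_0'$, which proves the lemma.
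\end{proof}

\subsection{Case (B): a limiting transport equation}\label{sub:B}

Take $\xi=\xi_*$ in Subsection \ref{sub:dec}. Note that $\xi\to\infty$, because $\kappa\to0$. In this subsection we replace $U$ by the comparable number $\lambda(\xi)/\xi^2$. Then
\[
\ell U=\xi^{-2},\qquad \omega^2\les U=o(\omega),\qquad a(|p|\xi)\asymp U^2|p|^{-3/2},\qquad \lambda_p\ell\to\hat\lambda_p\asymp|p|^{5/4}.
\]

\begin{lemma}\label{lem:apriori}
Let $f$ have label $\omega'=\omega(1+o(1))$, and let $I$ be an interval of length $\ell$. For every orbit of $f$, with steps $t_j=x_{j+1}-x_j$,
\[
\omega\sum_{x_j\in I}(t_j-\omega')^2\les\ell U^2 .
\]
Moreover, $\int_I(\tau_f-\omega')^2du\les\ell U^2$.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:dec} at the step $\omega'$, with $K=1$, and put $\tilde h=h-Z$. We have $|G|\les\omega U^2$. So by \eqref{eq:h}, the quantity $d_f(x,y)+\tilde h(y)-\tilde h(x)$ lies between
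\[
C^{-1}\omega(t-\omega')^2-C\omega(z^2+U^2)\quad\text{and}\quad C\omega\big((t-\omega')^2+z^2+U^2\big).
\]
If $\ell\le y-x\le5\ell$, we can join $x$ to $y$ by equal steps $\omega'+O(U)$. The upper bound and \eqref{eq:z} give $\tilde h(y)-\tilde h(x)\les\ell U^2$.

Now sum the lower bound along an orbit. This gives the first claim, and also $\tilde h(x_j)-\tilde h(x_0)\ge-C\ell U^2$ when $0\le x_j-x_0\le5\ell$. For any $y\in[x_0,x_0+2\ell]$, comparison with an orbit point $x_j\in[y+\ell,y+2\ell]$ shows that $\tilde h(y)-\tilde h(x_0)\ge-C\ell U^2$. Therefore the sum of $d_f$ along any chain of steps $\omega'$ and length at most $2\ell$ is $\les\ell U^2$. Average over the starting point and use \eqref{eq:d}.
\end{proof}

It follows that labels differ from rotation angles by $O(U)$. Neighboring rotation angles differ by $O(\omega^2)$, so neighboring labels differ by $O(U)$.

We now pass to the variables $T=x/\ell$ and $c\in\R$, where $c$ corresponds to the step
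\[
\omega_c=\omega+2\pi cU .
\]
Each gap $\Gamma$, with boundary curves $f,g$, determines the interval $I_\Gamma=\{c:\alpha_f\le\alpha(\omega_c)<\alpha_g\}$. By the above, $|I_\Gamma|\les1$. By Lemma \ref{lem:gap}, $|\Gamma|\asymp\omega U|I_\Gamma|$, and every interval $[x,f_\Gamma x]$ has $\mu_\Gamma$-measure $\asymp\omega^2U|I_\Gamma|$.

For $c\in I_\Gamma$, let $(S_c,d_c)$ be the convex combination of $(S_f,d_f)$ and $(S_g,d_g)$ whose constant is $\alpha(\omega_c)$. Put
\[
h_c=S_c-A_0'(\omega_c)x,\qquad E_c=(\tau_f-\omega_c)^2+(\tau_g-\omega_c)^2.
\]
By \eqref{eq:h}, \eqref{eq:S} and \eqref{eq:L},
\begin{gather}
h_c(x+\omega_c)-h_c(x)+d_c(x,x+\omega_c)=L(x,x+\omega_c),\label{eq:prelimit}\\
|h_c'(x)|\les\omega\big(|fx-x-\omega_c|+|gx-x-\omega_c|+b(x)\big).\notag
\end{gather}
By Lemma \ref{lem:apriori}, \eqref{eq:d} and \eqref{eq:piece}, the following limits exist along a subsequence, for all $p\neq0$:
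\begin{align*}
U^{-2}E_c&\to\fe, & (\omega U^2)^{-1}e^{-ip\xi x}d_c(x,x+\omega_c)&\to d_p,\\
\xi U^{-1}e^{-ip\xi x}h_c'&\to v_p, & (\omega U^2)^{-1}e^{-ip\xi x}F_p&\to V_p .
\end{align*}
Here $\fe$ and $d_p$ are weak limits of measures in the $(c,T)$ plane, $v_p$ is a weak limit in $L^2_{loc}$, and $V_p$ is a tempered distribution in $T$ alone.

The measure $\fe$ of $I\times[T,T+1]$ is $\les|I|$ for every interval $I$. By \eqref{eq:d}, \eqref{eq:z} and Bessel's inequality for the asymptotically orthogonal functions $e^{ip\xi x}$,
\begin{equation}\label{eq:dom}
|d_p|\les\fe,\qquad \sum_p|v_p|^2\,dc\,dT\les\fe .
\end{equation}
By \eqref{eq:piece}, if $\Theta$ is supported in any interval of length $\les\hat\lambda_p$ and its kernel has $L^1$ norm $\les1$, then
\begin{equation}\label{eq:Vpiece}
\norm{\Theta(D)V_p}_\infty\les|p|^{-3/2}.
\end{equation}
Since $\Lambda_\omega(\xi)/\omega\to-2$, equation \eqref{eq:extremal} gives
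\begin{equation}\label{eq:V1}
V_1\ne0 .
\end{equation}

Divide \eqref{eq:prelimit} by $\omega U^2$ and test it against $e^{-ip\xi x}\Phi_1(c)\Phi_2(T)$, where $\Phi_1\in C_c^\infty$ and $\Phi_2$ is a Schwartz function with compact spectrum. On the right, $L(x,x+\omega_c)-\sum F_p$ is $o(\omega U^2)$ in the mean, by \eqref{eq:L} and \eqref{eq:z}. On the left, write the difference of $h_c$ as an integral of $h_c'$, and move this integration onto the test function. A step $\omega_c$ advances $T$ by $2\pi\xi U(1+o(1))$, and advances $\xi x$ by $2\pi+2\pi c\,\xi U$. We obtain
\begin{equation}\label{eq:kinetic}
\frac1{ip}(\partial_T+ipc)\,v_p+d_p=V_p\qquad(p\ne0).
\end{equation}

We will show that $\fe=0$. Let $M$ be large, and put
\[
K=M^{12},\qquad w(c)=\psi(c/M),\qquad \theta(T)=\psi(T/M^2),\qquad \mathcal B=\{|c|\le M/4,\ |T|\le M^2/4\}.
\]
Let $\cE$ be the supremum of the measure $\fe$ over all translates of $\mathcal B$. It is finite. Define
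\[
V_p^K=\psi\Big(\frac D{K\hat\lambda_p}\Big)V_p,\qquad N_p=\int w'(c)\,v_p\,dc,\qquad \varrho_p=1-\frac{\sin6\pi p\theta}{6\pi p\theta},
\]
and
\[
\mathcal I=\sum_{p\ne0}\int\varrho_p\,V_p^K\,\overline{N_p}\,dT .
\]

\begin{lemma}\label{lem:hopfB}
We have $\fe(\mathcal B)\les|\mathcal I|+1/M$.
\end{lemma}

\begin{proof}
For $|\sigma|\le3\omega$, let $\varphi(x)=x+\sigma\theta(x/\ell)$. Let $d$ be the defect of either boundary curve of a gap $\Gamma$, and let $y=f_\Gamma x$. Since $\mu_\Gamma$ is invariant, \eqref{eq:defect} gives
\begin{equation}\label{eq:hopfB}
\int\big(d(\varphi x,\varphi y)-d(x,y)\big)\,d\mu_\Gamma=\int\big(A(\varphi x,\varphi y)-A(x,y)\big)\,d\mu_\Gamma .
\end{equation}
Let $w_\Gamma$ be the mean of $w$ over $I_\Gamma$ with respect to $d\alpha(\omega_c)$. We average \eqref{eq:hopfB} over $\sigma$, multiply by $w_\Gamma/(\omega^2U^3\ell)$, and sum over all gaps and over both choices of $d$. With this normalization, an integrand of size $\omega U^2$ on the support of $\theta$ contributes $O(M^3)$.

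\emph{The left side.} The term $d(x,y)$ is zero or $d_\Gamma(x,y)$. By Lemma \ref{lem:gap}(b) and \eqref{eq:farey}, its sum along an orbit crossing the support of $\theta$ is $\les_M\ell U^2/P$. So it contributes $o(1)$.

Let $\tau$ and $\omega'$ be the graph and the label belonging to $d$. Where $\theta=1$, \eqref{eq:d} bounds the mean of $d(\varphi x,\varphi y)$ from below by a multiple of $\omega$ times the mean of $(\tau(u+\sigma)-t)^2$. Next, $\alpha(\omega')=d(u,u)$ is the measure of
\[
\{(u',t'):\ 2|u'-u|\le t'\le\tau(u')\}.
\]
Replacing $\tau$ by the constant $t$, and $J$ by $\sin t'$, turns this measure into $\alpha(t)$. Hence
\[
|\omega'-t|\les\frac1\omega\int_{|\sigma|\le\omega}|\tau(u+\sigma)-t|\,d\sigma+b(x).
\]
For $c\in I_\Gamma$, the number $\omega_c$ lies between the two labels. So the two shifted defects together control $\omega$ times the mean of $E_c(u+\sigma)$, up to $O(\omega b^2)$. By \eqref{eq:z}, this error contributes $o(1)$. Every interval of length $2\omega$ has $\mu_\Gamma$-measure $\gtrsim\omega^2U|I_\Gamma|$. Thus the lower limit of the left side is $\gtrsim\fe(\mathcal B)$.

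\emph{The right side.} The map $\varphi$ changes $t$ by $O(U/M^2)$, and the change is odd in $\sigma$. So $A_0$ contributes $O(M^3\cdot M^{-4})$.

To $L$ we apply Lemma \ref{lem:dec}. The terms with $Z$ cancel by invariance. By Lemma \ref{lem:apriori}, the root mean square of $t-\omega$ along orbits is $\les MU$. So by \eqref{eq:z}, the error in \eqref{eq:dec} contributes $O(M^4K^{-1/2})+o(1)$.

There remains the mean of $G(\varphi x)-G(x)$. By \eqref{eq:G}, the harmonics $|p|>p_0$ contribute $O(M^3Kp_0^{-1/2})$. The other harmonics give $-\omega U^2(\Phi+o(1))$, where
\[
\Phi(x)=\sum_{0<|p|\le p_0}\varrho_p(T)V_p^K(T)\,e^{ip\xi x}.
\]
Since $\int|\Phi'|\les_{M,p_0}\ell/\omega$, Lemma \ref{lem:gap}(c) and \eqref{eq:farey} allow us to replace $\mu_\Gamma$ by $d\Psi$, with a total error $\les_{M,p_0}1/P$. On each $I_\Gamma$, the function $S_c$ is affine in $\alpha(\omega_c)$, so
\[
\sum_\Gamma w_\Gamma\Psi'=\int w\,\partial_cS_c'\,dc=\mathrm{const}-\int w'(c)\,h_c'\,dc .
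\]
The constant is $O(M\omega U)$, and it contributes $o(1)$ because $\Phi$ oscillates. The last term gives, in the limit, a fixed multiple of the part of $\mathcal I$ with $|p|\le p_0$. Finally, let $p_0\to\infty$.
\end{proof}

\begin{lemma}\label{lem:averaging}
We have $|\mathcal I|\les\cE/\sqrt M+1/M$.
\end{lemma}

\begin{proof}
Let $\chi(T)=\psi(T/8M^2)$ and $\tilde V_p=\chi V_p$. Since $\norm{\hat\chi}_{L^1}\les1$, the bound \eqref{eq:Vpiece} also holds for $\tilde V_p$. The kernel defining $V_p^K$ decays rapidly on the scale $1/(K\hat\lambda_p)$. So replacing $V_p$ by $\tilde V_p$ changes $\mathcal I$ by $O(1/M)$.

Multiply \eqref{eq:kinetic} by $\chi$ and apply $\Pi_{p,c}=\psi((D+pc)/p)$. For almost every $c$ we get $|\Pi_{p,c}\tilde V_p|\le Y_1+Y_2$. Here $\norm{Y_1}_{L^2}$ is controlled by the $L^2$ norm of $v_p(c,\cdot)$ on the support of $\chi$, and $\norm{Y_2}_{L^1}$ by the mass of $d_p(c,\cdot)$ there. Also, $|\Pi_{p,c}\tilde V_p|\les|p|^{-3/2}$ by \eqref{eq:Vpiece}. Therefore
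\[
|\Pi_{p,c}\tilde V_p|^2\les Y_1^2+|p|^{-3/2}Y_2 .
\]
Integrate over $T$, and over $c$ in an arbitrary interval $I$ of length $M$, and sum over $p$. By \eqref{eq:dom} and Plancherel's theorem,
\begin{equation}\label{eq:average}
\sum_p\int_{-\nu/p\in I}\big|\widehat{\tilde V_p}(\nu)\big|^2d\nu\les\cE .
\end{equation}

Now write
\[
\psi\Big(\frac D{K\hat\lambda_p}\Big)\tilde V_p=V_p^0+W_p',\qquad V_p^0=\psi\Big(\frac D{Mp}\Big)\tilde V_p,
\]
where $W_p$ has spectrum in $M|p|/2\le|\nu|\le K\hat\lambda_p$. By \eqref{eq:average},
\[
\sum\norm{V_p^0}_{L^2}^2\les\cE,\qquad \sum p^2\norm{W_p}_{L^2}^2\les\cE/M^2 .
\]
By \eqref{eq:Vpiece}, the dyadic block of $W_p$ at frequency $\nu$ is $\les|p|^{-3/2}(\nu^{-1}+\hat\lambda_p^{-1})$. So $\norm{W_p}_\infty\les|p|^{-5/2}\log M$.

Integrate \eqref{eq:kinetic} against $w'(c)$. The right side disappears, and we get
\[
N_p'=-ip\,(X_p+X_p^*),\qquad X_p=\int cw'v_p\,dc,\qquad X_p^*=\int w'd_p\,dc .
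\]
On the support of $\theta$, \eqref{eq:dom} gives $\sum\norm{N_p}_{L^2}^2\les\cE/M$ and $\sum\norm{X_p}_{L^2}^2\les M\cE$, and each measure $X_p^*$ has mass $\les\cE/M$. Also, $|\varrho_p|\le2$ and $|\varrho_p'|\les|p|$. We integrate the term $W_p'$ by parts and use the Cauchy--Schwarz inequality:
\[
|\mathcal I|\les\sqrt\cE\sqrt{\frac\cE M}+\frac{\sqrt\cE}M\Big(\sqrt{\frac\cE M}+\sqrt{M\cE}\Big)+\frac{\cE\log M}M+\frac1M .\qedhere
\]
\end{proof}

The two lemmas give $\fe(\mathcal B)\les\cE/\sqrt M+1/M$. The same bound, with the same constant, holds for the translate of $\mathcal B$ by any $(c_0,T_0)$. Indeed, we can repeat the construction with $\omega_{c_0}$ in place of $\omega$ and with the origin at $\ell T_0$; this only translates $\fe$. Taking the supremum, we get $\cE\les1/M$ for all large $M$. Hence $\fe=0$. By \eqref{eq:dom} and \eqref{eq:kinetic}, $V_1=0$, which contradicts \eqref{eq:V1}.

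\subsection{Case (C): improvement of flatness}\label{sub:C}

In this case the curvature varies by order one at the scale $1/\xi_0$. We use orbits with longer steps, $\omega=s/\xi_0$, where $s$ is large but fixed as $P\to\infty$. Then $\omega\to0$ and $\kappa\omega^{-1/4}=s^{-1/4}/10$.

Let $I_i=[i\omega,(i+1)\omega]$, with center $u_i$. Let $Q_i$ be the best uniform approximation of $n$ on $[u_i-100\omega,u_i+100\omega]$ by a polynomial of degree at most two, and let $\eta_i\omega^2$ be the error. Put $n_i=n-Q_i$ and $k_i=1-Q_i''$. By Lemma \ref{lem:reg}, $\eta_i+|k_i-1|\les s^{-1/4}$. For an integer $R$ and a sequence $\eta$, write
\[
\norm\eta_R^2=\sup_i\sum_{j=i+1}^{i+R}\eta_j^2,
\]
and let $\mathcal F_R(\omega)=\norm\eta_R^2$ for the sequence just defined.

\begin{lemma}\label{lem:flat}
There are constants $N,s_0,R_0,C$ such that for $s\ge s_0$ and $R\ge R_0$,
\[
\mathcal F_R(\omega/N)\le\tfrac12\mathcal F_R(\omega)+C/R+o(1).
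\]
\end{lemma}

\begin{proof}
We use two conventions. First, we omit errors which are $o(1)$ when lengths are measured in units of $\omega$; they are uniform in $i$. Second, in upper bounds a quantity with index $i$ stands for its sum over $|j-i|\le20$. This changes the norms $\norm\cdot_R$ only by a constant. It lets us use $Q_i$ on nearby intervals, since $|Q_i-Q_j|\les(\eta_i+\eta_j)\omega^2$ there.

Near $I_i$, the formulas of Subsection \ref{sub:curves} give
\begin{equation}\label{eq:model}
\begin{aligned}
A&=\tfrac16k_it^3+O(\eta_i\omega^3), & J&=k_it+n_i'(x)-n_i'(y),\\
-A_1&=\tfrac12k_it^2+tn_i'(x)+O(\eta_i\omega^2),\quad & A_2&=\tfrac12k_it^2-tn_i'(y)+O(\eta_i\omega^2).
\end{aligned}
\end{equation}
Consider a gap whose labels are comparable to $\omega$. We have $|\Gamma|\les\omega^2$, so Lemma \ref{lem:gap}(b) and \eqref{eq:farey} give $d_\Gamma\les\omega^3/P$ on $\Gamma$. By \eqref{eq:d}, its width is $o(\omega)$. Hence both defects are $o(\omega^3)$ on $\Gamma$, and by Lemma \ref{lem:gap}(a), its two labels differ by $o(\omega)$.

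For $c\in[\omega,2\omega]$, let $\tau_c,h_c,d_c$ belong to the curve with the largest label not exceeding $c$. This label is $c+o(\omega)$. Let $w$ be the square of the tent function of height $1$ on $[\omega,2\omega]$. Put
\[
v_i(c)^2=\frac1{\omega^3}\int_{I_i}(\tau_c-k_i^{-1/3}c)^2du,\qquad v_i^2=\frac1\omega\int w(c)\,v_i(c)^2dc,\qquad \beta_i^2=\frac1{\omega^3}\int_{I_i}n_i'^2dx .
\]

\emph{Step 1: two local estimates.} Substituting \eqref{eq:model} in \eqref{eq:S} gives
\[
|n_i'(x)|\les|(fx-x)-(x-f^{-1}x)|+\eta_i\omega .
\]
Therefore
\begin{equation}\label{eq:beta}
\beta_i\les v_i+\eta_i .
\end{equation}
Next, compute $c^3/3=d_c(u_i,u_i)$ as the measure of a triangle. If $\tau_c$ is replaced by a constant $\bar t\asymp\omega$, this measure becomes $k_i\bar t^{\,3}/3+O(\eta_i\omega^3)$, because the terms with $n_i'$ can be integrated. Taking $\bar t$ to be the local mean of $\tau_c$, we get
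\begin{equation}\label{eq:anchor}
v_i(c)^2\les\eta_i^2+\frac1{\omega^3}\min_{\bar t}\int_{|u-u_i|\le2\omega}(\tau_c-\bar t)^2du .
\end{equation}

\emph{Step 2: comparison with translates.} We claim that
\begin{equation}\label{eq:energyC}
\norm v_R^2+\norm\beta_R^2\les X:=\mathcal F_R(\omega)+1/R .
\end{equation}
On each gap, let $W$ be the value of $w$ at the lower label. Fix $u\in I_i$ and $t$. Let $I(t)$ be the set of $c\in[\omega,2\omega]$ for which $t$ lies between $\tau_c(u)$ and $k_i^{-1/3}c$. It is an interval lying on one side of $k_i^{1/3}t$. Since $|w'|\les\sqrt w/\omega$, and $\sqrt w$ is concave on its support,
\[
|W-w(k_i^{1/3}t)|^2\les\frac1{\omega^2}\Big(\int_{I(t)}\sqrt w\,dc\Big)^2\les\frac1{\omega^2}\int_{I(t)}w(c)\,|c-k_i^{1/3}t|\,dc .
\]
Integrating in $t$ and $u$, and using \eqref{eq:model}, we find that $\mathcal W=WJ$ satisfies
\begin{equation}\label{eq:W}
\norm{\mathcal W-k_it\,w(k_i^{1/3}t)}_{L^2(u\in I_i)}\les\omega^2(v_i+\beta_i+\eta_i).
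\end{equation}

Take $R$ consecutive intervals $I_i$, centered at $x_0$. For $|\sigma|\le6\omega$, let $\varphi(x)=x+\sigma\psi((x-x_0)/4R\omega)$, acting on both coordinates. By \eqref{eq:defect} and Lemma \ref{lem:gap}(a),
\[
\int(d\circ\varphi^{\pm1}-d)\,\mathcal W\,dx\,dy=\int(A\circ\varphi^{\pm1}-A)\,\mathcal W\,dx\,dy,
\]
where on each gap $d$ is the defect of the lower curve. Add the two identities, and change variables on the right side of the second. Since $d\circ\varphi^{-1}\ge0$, and $d$ is negligible on its own gap,
\begin{equation}\label{eq:hopfC}
\int(d\circ\varphi)\,\mathcal W\,dx\,dy\le\int(A\circ\varphi-A)\big(\mathcal W-\varphi'(x)\varphi'(y)\,\mathcal W\circ\varphi\big)\,dx\,dy .
\end{equation}
We have $\varphi'=1+O(1/R)$. By \eqref{eq:model}, \eqref{eq:beta} and \eqref{eq:W}, the right side is
\[
\les\omega^6\sum(\eta_i+1/R)(v_i+\eta_i+1/R)\les\omega^6\big(\sqrt X\,\norm v_R+X\big),
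\]
where the sum has $O(R)$ terms.

Average the left side of \eqref{eq:hopfC} over $\sigma$. By Lemma \ref{lem:gap}(a), the part of a gap with $x\in[u_i,gu_i]$ has measure at least $\alpha_g-\alpha_f$. So \eqref{eq:d} and \eqref{eq:anchor} show that this average is $\gtrsim\omega^6(\sum v_i^2-CX)$, with the sum over the chosen intervals. Taking the supremum over the choice of intervals gives $\norm v_R^2\les\sqrt X\norm v_R+X$. This proves \eqref{eq:energyC}.

\emph{Step 3: intermediate frequencies.} Fix a large $\Xi$ and a small $\delta>0$. Write $n=n^{lo}+\Theta n+n^{hi}$, where
\[
n^{lo}=\psi(\omega D/400)\,n,\qquad \Theta=\psi(\omega D/\Xi)-\psi(\omega D/400).
\]
Let $R\ge1/\delta$, and let $s$ be so large that $|k_i-1|\le\delta$ and $|\tau_c-c|\le\delta\omega$ (Lemma \ref{lem:steps}). Put $\tilde d_c(x)=d_c(x,x+c)$. By \eqref{eq:h} and \eqref{eq:lin},
\begin{equation}\label{eq:cohom}
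\Lambda_c(D)n=(e^{icD}-1)h_c+\tilde d_c .
\end{equation}
By \eqref{eq:S} and \eqref{eq:model}, the function $h_c'$ is constant near $I_i$ up to an error of root mean square $\les\omega^2(v_i(c)+\beta_i+\eta_i)$.

Likewise, $\tilde d_c$ is constant near $I_i$ up to an error of root mean square $\les\delta\omega^3(v_i(c)+\beta_i+\eta_i)$. Indeed, its triangle has diameter $O(\delta\omega)$. Replacing $\tau_c$ by $k_i^{-1/3}c$ and $J$ by $k_it$ makes its measure independent of $x$. The change is bounded by $\omega$ times integrals of $|\tau_c-k_i^{-1/3}c|$ and $|n_i'|$ over intervals of length $O(\delta\omega)$ which move with $x$.

The kernel of $\Theta$ annihilates polynomials and decays rapidly on the scale $\omega$. So by \eqref{eq:energyC}, after averaging over $c\in[\frac54\omega,\frac74\omega]$,
\[
\omega^2\norm{\Theta n}^2+\norm{\Theta h_c}^2+\delta^{-2}\norm{\Theta\tilde d_c}^2\les_\Xi\omega^7X,
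\]
where the norm is that of $L^2$ with the weight $(1+|x-x_0|/R\omega)^{-4}$.

Let $\chi=\chi_0((x-x_0)/R\omega)$, where $\chi_0$ is a Schwartz function with spectrum in $[-1,1]$ and $\chi_0\ge1$ on $[-1,1]$. Apply $\chi\Theta$ to \eqref{eq:cohom}. Moving $\chi$ past a shift of size $O(\omega)$ produces a factor $1/R\le\delta$. Hence
\[
\Lambda_c(D)(\chi\Theta n)=(e^{icD}-1)(\chi\Theta h_c)+r_c,
\]
where the mean of $\norm{r_c}_{L^2}^2$ is $\les_\Xi\delta^2\omega^7X$.

Every frequency $\zeta$ of $\chi\Theta n$ satisfies $|\zeta|\ge100/\omega$. For such $\zeta$, a proportion $\gtrsim\delta$ of the values of $c$ satisfy $|e^{ic\zeta}-1|\le\delta$, and for these values $|\Lambda_c(\zeta)|\ge\omega$. Take Fourier transforms, and integrate the squares first over these $c$ and then over $\zeta$. We get $\delta\omega^2\norm{\chi\Theta n}_{L^2}^2\les_\Xi\delta^2\omega^7X$. Since $x_0$ is arbitrary, (F2) gives
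\begin{equation}\label{eq:mid}
\big\lVert\omega^{-2}\sup\nolimits_{I_i}|\Theta n|\big\rVert_R^2\les_\Xi\delta X .
\end{equation}

\emph{Step 4: the smaller scale.} The operators $n\mapsto(n^{lo})'''$ and $n\mapsto n^{hi}$ annihilate $Q_i$ and have rapidly decaying kernels. The second one acts on $n_i'$ by a kernel of $L^2$ norm $\les(\omega/\Xi)^{1/2}$. Hence
\[
\big\lVert\omega\sup\nolimits_{I_i}|(n^{lo})'''|\big\rVert_R^2\les X,\qquad \big\lVert\omega^{-2}\sup\nolimits_{I_i}|n^{hi}|\big\rVert_R^2\les X/\Xi .
\]
At the scale $\omega/N$, approximate $n$ by the quadratic Taylor polynomial of $n^{lo}$. Each $I_i$ contains $N$ of the new intervals. With \eqref{eq:mid}, we get
\[
\mathcal F_R(\omega/N)\le C\big(N^{-1}+N^5\Xi^{-1}+C_\Xi N^5\delta\big)X .
\]
Choose $N$, then $\Xi$, and then $\delta$, so that the factor in front of $X$ is at most $\frac12$. This determines $s_0$ and $R_0$.
\end{proof}

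We always have $\mathcal F_R\les R$. Applying Lemma \ref{lem:flat} $j$ times, starting from $s=N^js_0$, gives
\[
\limsup_{P\to\infty}\mathcal F_R(s_0/\xi_0)\les2^{-j}R+1/R .
\]
Let $j\to\infty$ and then $R\to\infty$. We conclude that $\sup_i\eta_i\to0$ at the scale $\omega=s_0/\xi_0$.

In Case (C) we have $\lambda(\xi_*)\asymp\xi_0$ and $\lambda(\xi_*)\le\xi_*/10$. So the kernel of the multiplier in \eqref{eq:extremal} annihilates polynomials and decays rapidly on the scale $1/\xi_0$. The left side of \eqref{eq:extremal} is therefore $\les\xi_0^{-2}\sup_i\eta_i=o(\xi_0^{-2})$. Its right side is $\asymp\xi_0^{-2}$, a contradiction.

\subsection{Finishing the proof of Theorem \ref{thm:main}}\label{sub:end}

All three cases are impossible. Case (A) used the rotation numbers $\frac1q$, $q\ge3$. Cases (B) and (C) used only rotation numbers which have numerator at most $P$ and tend to zero, so they are eventually smaller than $\rho_0$. This proves Theorem \ref{thm:local}.

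Let $P_1$ and $\eps$ be given by Theorem \ref{thm:local} for $\rho_0=\frac12$. Bonnesen's inequality (see \cite{Os}) states that
\[
\mathrm{perimeter}^2-4\pi\,\mathrm{area}\ge\pi^2(\text{circumradius}-\text{inradius})^2 .
\]
Together with Theorem \ref{thm:iso}, it gives $P\ge P_1$ such that every domain satisfying the assumption of Theorem \ref{thm:main} has an affine image within Hausdorff distance $\eps$ of the unit disc. Affine maps conjugate symplectic billiards, so Theorem \ref{thm:local} applies to this image. Hence the domain is an ellipse. \qed

\end{document}
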